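\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathfrak F}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\cc}{\mathfrak c}

\begin{document}
\title{Directional Transience Implies Ballisticity for Random Walk in Mixing Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly elliptic random walk in a strong mixing environment on $\Z^d$, $d\ge2$, which is transient in one direction has a deterministic non-zero velocity. The environment may be any stationary field with finite range of dependence, or more generally with mixing rate $g>\log(1/\kappa)$, where $\kappa$ is the ellipticity constant. We also show that backtracking probabilities decay faster than every power. For the Gibbsian environments of Guerra and of Guerra, Valle and Vares, it follows that directional transience is equivalent to Sznitman's condition $(T')$ and implies an annealed invariance principle. The ballisticity conjecture was previously known for i.i.d.\ environments.
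\end{abstract}
\maketitle

\section{Introduction}

Random walk in a random environment (RWRE) models a particle moving through a disordered medium that does not change in time. A basic problem is to find the weakest assumption under which the particle has non-zero speed. Transience in some direction is necessary. In dimension one it is not sufficient, because the walk cannot avoid traps. The \emph{ballisticity conjecture} asserts that it is sufficient in uniformly elliptic environments when $d\ge2$.

For i.i.d.\ environments, positive speed was first obtained from quantitative hypotheses. These are Kalikow's condition \cite{Ka81,SZ99}, Sznitman's conditions $(T)$ and $(T')$ \cite{Sz01,Sz02}, and the polynomial condition of \cite{BDR14}. The last three are equivalent \cite{BDR14,GR20}. The i.i.d.\ conjecture itself was proved in a recent preprint of OpenAI \cite{OAI}.

For dependent environments, Comets and Zeitouni \cite{CZ04,CZ05} and Rassoul-Agha \cite{RA03} worked under conditions of Kalikow type. Guerra \cite{Gue19} replaced these by $(T)$, and Guerra, Valle and Vares \cite{GVV} by a polynomial condition; see \cite{Gue20} for a further weakening. Each of these hypotheses imposes a drift, or a rate of decay for backtracking probabilities. The asymptotic direction of \cite{GR17} also rests on a polynomial condition. In this article we assume transience only.

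Let us fix notation. Let $d\ge2$ and $\kappa>0$. An environment $\omega$ assigns to each $x\in\Z^d$ a probability vector $(\omega(x,e))_{|e|=1}$ with $\omega(x,e)\ge\kappa$. Its law $\PP$ is translation invariant, and $\F_A$ is the $\sigma$-algebra generated by the environment in $A\subset\Z^d$. The quenched law $P_{x,\omega}$ is that of the Markov chain $(X_n)$ started at $x$ with these transition probabilities. The annealed law is $P_x=\PP\otimes P_{x,\omega}$. We write $|\cdot|$ for the Euclidean norm, and $|\cdot|_1$, $d_1$ for the $\ell_1$ norm and distance.

\begin{definition}
Condition $\mathbf{(M)}_g$ holds if there are $C_M<\infty$ and an integer $r\ge1$ with the following property. Let $A,B$ be finite sets with $d_1(A,B)\ge r$, and let $f,f'\ge0$ be $\F_A$- and $\F_B$-measurable. Then
\begin{equation}\label{M}
e^{-I(A,B)}\,\EE f\,\EE f'\le\EE[ff']\le e^{I(A,B)}\,\EE f\,\EE f',\qquad
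I(A,B):=C_M\sum_{x\in A,\,y\in B}e^{-g|x-y|_1}.
\end{equation}
\end{definition}

We call $I(A,B)$ the \emph{interaction} of $A$ and $B$. By martingale convergence, \eqref{M} extends to infinite sets. A field with finite range of dependence satisfies $\mathbf{(M)}_g$ for every $g$.

The strong mixing Markov fields $\mathbf{(SMG)}_{C,g}$ of \cite{Guo14,Gue19,GVV} also satisfy $\mathbf{(M)}_g$. For them, changing the boundary condition of a finite set $V\supset A$ on $B'\subset V^c$ changes the conditional law in $A$ by a density at most $e^{I(A,B')}$, provided $d_1(A,V^c)\ge r$. To get \eqref{M}, let $V$ be a growing box with $B$ removed. Condition $\mathbf{(SM)}_{C,g}$ of \cite{Gue19} implies $\mathbf{(SMG)}_{C',g}$ for a larger $C'$.

\begin{theorem}\label{main}
Let $d\ge2$ and $\ell\in\mathbb S^{d-1}$. Assume $\mathbf{(M)}_g$ with
\begin{equation}\label{R}
g>\log(1/\kappa),
\end{equation}
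and suppose that $X_n\cdot\ell\to\infty$, $P_0$-a.s. Then:
\begin{enumerate}
\item[(i)] there is a deterministic $v$ with $v\cdot\ell>0$ such that $X_n/n\to v$, $P_0$-a.s.;
\item[(ii)] for all $\ell'$ in a neighborhood of $\ell$ and all $b,\beta>0$,
\[
\lim_{L\to\infty}L^\beta\,P_0\big[X_n\cdot\ell'\text{ enters }(-\infty,-bL]\text{ before }[L,\infty)\big]=0.
\]
\end{enumerate}
\end{theorem}

Recall that $(T')|\ell$ requires the probabilities in (ii) to be $O(e^{-L^\gamma})$ for every $\gamma<1$.

\begin{corollary}\label{cor}
Let $d\ge2$ and assume $\mathbf{(SMG)}_{C,g}$ with $g>2\log(2/\kappa)$. Then $X_n\cdot\ell\to\infty$ a.s.\ if and only if $(T')|\ell$ holds. In that case $n^{-1/2}(X_{[nt]}-ntv)$ converges in law under $P_0$ to a Brownian motion with non-degenerate covariance.
\end{corollary}

The ellipticity constant is called $2\kappa$ in \cite{Gue19,GVV}. In our notation the invariance principle of \cite{Gue19} assumes $g>18\log(2/\kappa)$. Its hypothesis $(T)$ can therefore be replaced by transience in a single direction. We use \eqref{R} only in Proposition \ref{dir} and in Step 3 of Proposition \ref{split}, and we do not know whether it can be removed.

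The plan of the proof is that of \cite{OAI}, although no result of that paper is invoked. The following ideas are due to \cite{OAI}: the reduction to a polynomial bound on a quenched crossing probability, the radius argument in Proposition \ref{dir}, the distinction between Gaussian and non-Gaussian scales, the retention of quenched mass in narrow tubes and in separated positions, and the stationary limit of episodes under a conditioning of logarithmic entropy.

That proof uses exactly independent renewal blocks, for one walk and for two, and the independence of a half-space from its complement. Neither is available under $\mathbf{(M)}_g$, where two half-spaces may have infinite interaction at any distance. We replace them by four arguments:
\begin{itemize}
\item a renewal structure which limits the time spent near the starting level;
\item a decoupling of two walks through a harmonic function;
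\item a contracting recursion for the time two walks need to separate;
\item a final step which involves three numerical sequences, and no limit of environments or of endpoint distributions.
\end{itemize}

The article is organized as follows. Section \ref{s2} constructs the approximate renewal structure, obtains an asymptotic direction and states the crossing estimate, Theorem \ref{cross}. Section \ref{s3} shows that two walks in the same environment separate on the annealed fluctuation scale. Section \ref{s4} uses this to keep several walks apart in a typical environment. Section \ref{s5} proves the crossing estimate, and Section \ref{s6} deduces Theorem \ref{main} and Corollary \ref{cor}.

The hypotheses of Theorem \ref{main} are in force throughout. Constants $c,C$ may change from line to line. Unless a statement allows otherwise, they depend only on $\PP$ and $\ell$. Dependence on a number $k$ of walks is shown by a subscript.

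\section{Directional Transience and the Approximate Renewal Structure}\label{s2}

\subsection{Approximate Renewal Structure}
Let $h$ be a linear form with $|h(x)|\le|x|_1$ and $h(e)=1$ for some lattice unit vector $e$. Suppose that $h(X_n)\to\infty$ a.s. Following \cite{CZ04}, we declare each step \emph{forced} with probability $\kappa$, independently. A forced step equals $e$. Any other step from $x$ has law $(\omega(x,\cdot)-\kappa\delta_e)/(1-\kappa)$. Forced steps do not use the environment. Prefixing enough of them to the walk gives the following fact.
\begin{equation}\label{prefix}
\begin{gathered}
\text{If $\varphi$ is superadditive, $\varphi(0)=0$, $\varphi(e)>0$ and $\varphi(X_n)\to\infty$ a.s.,}\\
\text{then }P_0[\varphi(X_n)\ge0\ \ \forall n]>0.
\end{gathered}
\end{equation}

Fix $g'\in(\log(1/\kappa),g)$. A \emph{barrier event} $\DD$ is an event of one of two types.
\begin{enumerate}
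\item[(a)] The path stays in $X_0+K$. Here $K\ni e$ is a closed convex cone on which $h(x)\ge\zeta|x|$, for some $\zeta>0$.
\item[(b)] One has $h(X_n-X_0)\ge0$ for all $n$, and $\#\{n:h(X_n-X_0)<j\}\le Ae^{g'j}$ for all integers $j\ge1$. Here $A\ge1$ is a constant.
\end{enumerate}
A violation of $\DD$ is detected at a finite time. Since $g'<g$, the range of a path in $\DD$ started at $0$ has interaction at most $\varepsilon_L$ with $\{h\le-L\}$, where $\varepsilon_L<\infty$ and $\varepsilon_L\to0$.

Call $m$ a \emph{record time} if $h(X_m)=\max_{n\le m}h(X_n)$. Barrier events are \emph{nested} in the following sense. Suppose that a path respects $\DD$ up to a record time, then makes one or more steps $e$, and then follows a path in $\DD$. Then the whole path lies in $\DD$. For (a) this is convexity. For (b), whenever the $j$th count changes it is at most $2Ae^{g'(j-1)}+j\le Ae^{g'j}$, because $e^{-g'}\le1/4$.

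Assume $P_0[\DD]>0$, set $P^\DD=P_0[\,\cdot\,|\DD]$ and fix $L\ge r$. Starting at a record time, wait for a record time followed by $L$ forced steps. At the end of these steps, test whether the shifted path lies in $\DD$. If a violation occurs, start waiting again from that moment. The time at which the successful test begins is a \emph{renewal time}. Iterating from $\tau_0=0$ defines $\tau_1<\tau_2<\cdots$. Put $W=h(X_{\tau_1})$, so that $W\ge L$.

\begin{lemma}\label{ren}
\begin{enumerate}
\item[(i)] Given the path up to a renewal time, the law of the shifted future has density between $e^{-2\varepsilon_L}$ and $e^{2\varepsilon_L}$ with respect to $P^\DD$.
\item[(ii)] Start the procedure at a stopping time which is a record time. The number of tests, and the height gained in each wait, have geometric tails. A test fails after gaining height $s$ with conditional probability at most
\[
e^{\varepsilon_L}P_0[\DD\text{ is first violated after $h$ reaches }s].
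\]
Hence the renewal time is finite, and the height gained is tight, uniformly in the starting time.
\item[(iii)] $E^\DD W<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a test begins at $x$. The quenched weight of the past depends only on the environment in $\{h\le h(x)-L\}$. Apply \eqref{M} to this weight and to the weight of each finite continuation respecting $\DD$. Every such continuation has conditional probability within $e^{\pm\varepsilon_L}$ of its annealed probability. This gives (ii). By nesting, knowing that $x$ is a renewal point restricts the future only through $\DD$. This gives (i).

For (iii) we count renewals, as in \cite{Si07}. Let $j\ge1$ be an integer. With probability at least $\kappa^Le^{-\varepsilon_L}P_0[\DD]$, the first entrance into $\{h\ge j\}$ is followed by $L$ forced steps and then by a path in $\DD$. By nesting, no test begun by the end of these steps can fail once they have started. So some $\tau_i$ falls among them. The expected number of $i$ with $h(X_{\tau_i})\le j$ therefore grows linearly in $j$. This number is at most $j+1$. If $E^\DD W=\infty$, it is $o(j)$ a.s.\ by (i), which is a contradiction.
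\end{proof}

We shall also use the following consequence of (i), obtained by comparison with i.i.d.\ sequences (see \cite[Lemma 9]{Guo14}).
\begin{equation}\label{lln}
\begin{gathered}
\text{The averages of a nonnegative function of the blocks $[\tau_i,\tau_{i+1}]$ have}\\
\text{all their limit points within a factor $e^{\pm2\varepsilon_L}$ of its $P^\DD$-mean.}
\end{gathered}
\end{equation}

\subsection{The Asymptotic Direction}

\begin{proposition}\label{dir}
There is a deterministic $\hat v$ with $\hat v\cdot\ell>0$ such that $X_n/|X_n|\to\hat v$ a.s.
\end{proposition}

\begin{proof}
Take $h(x)=x\cdot\ell/|\ell|_\infty$ and $\DD$ of type (b). From any point of height less than $j$, the walk reaches $\{h<0\}$ within $j$ steps with probability at least $\kappa^j$. Hence
\[
P_0[\DD]\ge P_0[h(X_n)\ge0\ \ \forall n]-\sum_{j\ge1}(1-\kappa^j)^{\lfloor Ae^{g'j}/j\rfloor}.
\]
This is positive for large $A$, by \eqref{prefix}. Fix such an $A$, and $L\ge2r$ with $e^{2\varepsilon_L}\le2$. Let $R_i$ be the largest distance from $X_{\tau_{i-1}}$ reached during $[\tau_{i-1},\tau_i]$. We claim that $E^\DD R_1<\infty$. The argument is adapted from \cite[Section 2]{OAI}.

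Suppose the claim is false. Then $m(s)=E^\DD[R_1\wedge s]$ is concave, unbounded and $o(s)$. For large $a$, let $N$ be the largest integer with $m(aN)\le a/8$. Then $m(aN)>a/16$.

\emph{Step 1.} Under $P^\DD$, the variables $R_i\wedge2aN$ are dominated by i.i.d.\ variables of mean at most $2m(2aN)\le a/2$. By the maximal ergodic inequality, with probability at least $1/2$ we have $R_1+\dots+R_i\le ai$ for all $i\le N$. On this event,
\begin{equation}\label{templ}
|X_n|\le a(1+h(X_n))\quad\text{until $h$ reaches }N.
\end{equation}

\emph{Step 2.} Fix $b\ge5$ with $g(b-2)/(b+1)>g'$, and a lattice unit vector $u$. Put
\[
\psi(x)=u\cdot x+ba\,h(x),\qquad \Xi_n=\frac{\psi(X_n)}{a(1+\max_{j\le n}h(X_j))},
\]
and let $T$ be the first time that $h(X_n)\notin[0,N)$.

Suppose that $\Xi$ first exceeds some $t>0$ at a time $n<T$. Then $\psi(X_n)$ is the maximum of $\psi$ over the past, and $\Xi_n\le t+b+1$. Continue with $L$ forced steps, and then with a path respecting $\DD$ and \eqref{templ} until it has gained height $N$. A site $z$ of this continuation with $h(z-X_n)=s$ satisfies $|z-X_n|\le2as$. Thus
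\[
(b-2)as\le\psi(z-X_n)\le(b+2)as .
\]
By the lower bound, $z$ is at $\ell_1$-distance at least $s(b-2)/(b+1)$ from the past. By the choice of $b$, the part after the forced steps has bounded interaction with the past. So these continuations have conditional probability at least $c$, uniformly in $a$ and $t$. By the upper bound, they keep $\Xi\le t+2b+3$ until $T$. Iterating over thresholds,
\begin{equation}\label{expB}
P_0\big[\max_{n<T}\Xi_n>t\big]\le Ce^{-ct}.
\end{equation}

\emph{Step 3.} Choose $C'$ with $P^\DD[h(X_{\tau_{i-1}})>(C'-1)i]\le1/4$ for all $i$. Given $t\ge C'$, choose $i_0$ with $\sum_{i\ge i_0}P^\DD[W>i]\le1/(80t)$. For large $a$,
\[
\sum_{i_0\le i<N/C'}P^\DD[R_1\ge2tai,\ W\le i]\ge\frac{m(aN)-m(2tai_0)}{2ta}-\frac1{80t}\ge\frac1{80t}.
\]
Consider the events $\{R_i\ge2tai,\ h(X_{\tau_i})\le C'i\}$ for $i$ in this range. Decomposing according to the first that occurs, and using Lemma \ref{ren}(i), their union has $P^\DD$-probability at least $1/(320t)$. On this union, $\max_{n<T}\Xi_n\ge ct$ for one of the $2d$ choices of $u$. For large $t$ this contradicts \eqref{expB}, and the claim follows.

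By the claim and \eqref{lln}, $\limsup|X_n|/h(X_n)$ is bounded by a deterministic constant. By \eqref{prefix}, the event of type (a) for the cone $\{h(x)\ge\zeta|x|\}$ has positive probability when $\zeta$ is small. For the associated blocks, $R_1\le W/\zeta$ under $P^\DD$, whatever the value of $L$. By \eqref{lln}, all limit points of $X_n/h(X_n)$ lie within $C\varepsilon_L$ of a deterministic vector. Let $L\to\infty$.
\end{proof}

\subsection{Levels, Clouds and Restarts}\label{clouds}
Since $\hat v\cdot\ell>0$, after permuting and reflecting the axes we have $\hat v\cdot e_1>0$ and $\ell\cdot e_1>0$. Fix $\zeta>0$ so small that $\hat v$ and $e_1$ are interior to
\[
K=\{x:\ x\cdot\ell\ge\zeta|x|,\ \ x\cdot e_1\ge\zeta|x|\}.
\]
Until Section \ref{s6} we take $h(x)=x\cdot e_1$ and $e=e_1$, and renewal times refer to the cone $K$. We call $x\cdot e_1$ the \emph{level} of $x$. Let $T_j$ be the hitting time of level $j$, and $Y_j=X_{T_j}\cdot e_2$. Let $\F_j$ be generated by the environment strictly below level $j$.

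For a walk started at a site $x$ of level $b$, put $D_j=Y_{b+j}-Y_b$. Let $\CC_j$ be the event that, up to $T_{b+j}$, its first $r$ steps are forced and it then stays in $x+re_1+K$. Put $\CC=\bigcap_j\CC_j$ and $p=P_0[\CC]$. By \eqref{prefix}, $p>0$.

\smallskip\noindent\emph{Fresh start.}
Let $x,x'$ have level $b$, and let $L\ge r$. By \eqref{M}, the law of the environment in $\{x,x'\}+Le_1+K$ given $\F_b$ has density within $e^{\pm2\varepsilon_L}$ of its unconditional law. This persists at stopping levels. It also persists if we condition on the paths of any walks up to level $b$, since their quenched laws are $\F_b$-measurable. In particular, consider an event concerning the next $j\le\infty$ levels of one or two walks, which requires $\CC_j$ of each of them. Its conditional probability is within a constant factor of its annealed probability.

\smallskip\noindent\emph{Clouds.}
Let $\Pi_j(x,y)$ be the quenched probability that the walk from $x$ stays in $x+K$ until it has climbed $j$ levels, and is then at $y$. Let $\sigma$ be a finite $(\F_j)$-stopping time. A \emph{$k$-cloud} at level $\sigma$ is a non-zero finite $\F_\sigma$-measurable measure $\nu$ on $k$-tuples of sites of that level. Its \emph{separation} is the minimum of $|(x_i-x_{i'})\cdot e_2|$ over $i\ne i'$ and over its support.

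A cloud $\nu'\le\nu\Pi_j^{\otimes k}$ at level $\sigma+j$ is a \emph{descendant} of $\nu$. Its \emph{cost} is $k^{-1}\log(|\nu|/|\nu'|)$, where $|\nu|$ is the total mass. Descendants of descendants are descendants, and costs add. We write
\[
\cc(j,S)=\text{the least cost of a descendant at level $\sigma+j$ with separation at least }S.
\]
The function $\cc(j,0)$ is nondecreasing, with increments at most $\log(1/\kappa)$. Since $e_1$ is interior to $K$, prescribing all steps shows that
\begin{equation}\label{ell}
\text{the separation can be increased by $G\ge1$ in $C_kG$ levels, at cost at most }C_kG.
\end{equation}

Run $k$ walks from a cloud, independently given $\omega$. The \emph{fraction} of an event is its quenched probability, averaged over $\nu/|\nu|$. Markov's inequality gives two facts which we use without comment; all probabilities in them are conditional on $\F_\sigma$.
\begin{itemize}
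\item If for each tuple the quenched probability is at least $\delta$, except with probability $\varepsilon$, then the fraction is at least $\delta/2$, except with probability $2\varepsilon$.
\item If for each tuple the quenched probability has mean at least $c$, then the fraction is at least $c/2$ with probability at least $c/2$.
\end{itemize}

\smallskip\noindent\emph{Restarts.}
Let $\mathcal E_j$ be decreasing events, determined by the next $j$ levels, which keep each walk in its cone. Retain the paths in $\mathcal E_j$ as long as their fraction is at least $\delta^k$. The first $j$ at which this is false is a \emph{failure}. At a failure, retain the paths in $\mathcal E_{j-1}$, add a forced step to each walk, and begin a new \emph{piece} from the resulting cloud. This produces descendants at all later levels, and each piece costs at most $\log(1/(\kappa\delta))$. If each piece fails with conditional probability at most $\varepsilon$, then $n$ failures occur with probability at most $\varepsilon^n$.

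\begin{lemma}\label{many}
\begin{enumerate}
\item[(i)] $\EE\big[P_{0,\omega}[\CC]^{-\lambda_0}\big]<\infty$ for some $\lambda_0>0$.
\item[(ii)] There is $\delta_0>0$, and for each $k$ there is $s_k$, with the following property. For a $k$-cloud of separation at least $s_k$, the event that all walks lie in $\CC$ has fraction at least $\delta_0^k$, except with conditional probability $e^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Restart one walk with $\mathcal E_j=\CC_j$ and $\delta$ small. By the fresh start, each piece fails with probability at most $1-c$. The concatenated paths lie in $\CC$. Hence $\PP[P_{0,\omega}[\CC]<(\kappa\delta)^n]\le(1-c)^n$.

(ii) Put $a_H(x)=P_{x,\omega}[\CC_H]$, which decreases to $P_{x,\omega}[\CC]>0$. Choose $H$ such that $P_{x,\omega}[\CC]\ge a_H(x)/2$ except with conditional probability $e^{-k}/(4k)$. If $s_k$ is large, the $a_H(x_i)$ depend on truncated cones whose mutual interactions sum to at most $1$. By \eqref{M} and (i), $\EE[\prod_ia_H(x_i)^{-\lambda_0}|\F_\sigma]\le C^k$. So there is $\delta$, independent of $k$, such that $\prod_ia_H(x_i)\ge\delta^k$ except with probability $e^{-k}/4$. Take $\delta_0=\delta/4$.
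\end{proof}

\subsection{General Proof Strategy}
Let $A_N$ be the total mass of $\Pi_N(0,\cdot)$. It is the quenched probability of reaching level $N$ inside $K$. Theorem \ref{main} will follow from the next estimate.

\begin{theorem}\label{cross}
For all $\eta,\beta>0$ and all large $N$, one has $\PP[A_N<N^{-\eta}]\le N^{-\beta}$.
\end{theorem}

Clouds enter through the following consequence of the convexity of $K$:
\begin{equation}\label{link}
\log(A_\sigma/A_{\sigma+j})\le\text{the cost of any descendant of $\Pi_\sigma(0,\cdot)^{\otimes k}$ at a level}\ge\sigma+j.
\end{equation}
In Lemma \ref{many}(ii), the cost does not depend on $k$, while the failure probability is $e^{-k}$. A separated cloud is therefore very hard to trap. Most of the work consists in creating and keeping separation, with no rate in the transience assumption.

\section{Preliminary Estimates: Transversal Fluctuations}\label{s3}

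\subsection{The Annealed Scale}
For two independent annealed walks $X$ and $\tilde X$, put
\[
q(u,s)=P_0\otimes P_0\big[\text{both lie in }\CC,\ \max_{j\le u}|D_j-\tilde D_j|\ge s\big].
\]
Let $w(u)$ be the largest integer $s\ge0$ with $q(u,s)\ge p^2/2$. Then $w$ is nondecreasing, $w(1)=0$ and $w(u)\le Cu$. A \emph{curve} is a deterministic real sequence $\gamma$ with $\gamma_0=0$.

\begin{lemma}\label{scale}
We have $w(u)\ge1$ for large $u$. There are $B>1$ and $\alpha>0$ such that
\begin{equation}\label{dbl}
w(Bu)\ge2w(u),\qquad w(\theta u)\le2\theta^\alpha w(u)\qquad(u>0,\ 0<\theta\le1).
\end{equation}
If $v\le U$ and $w(U)\ge1$, there is a curve $\gamma$ with
\begin{equation}\label{curve}
P_0\big[\CC,\ \max_{j\le v}|D_j-\gamma_j|\ge4w(U)\big]\le Cv/U.
\end{equation}
\end{lemma}

\begin{proof}
By ellipticity, $D-\tilde D$ changes at each level with conditional probability at least $c$. This proves the first assertion.

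By symmetry and the fresh start, from any stopping level $D-\tilde D$ increases by $w(u)$ within $u$ levels with conditional probability at least $c$. So it increases by $4w(u)$ within $4u$ levels with conditional probability at least $c^4$. For large $B$, such an increase occurs before level $Bu$ with probability at least $1-p^2/2$. This gives the first inequality of \eqref{dbl}, and iteration gives the second.

Let $x=q(v,4w(U))$. In each of $\lfloor U/v\rfloor$ successive windows, $D-\tilde D$ changes by $4w(U)$ with conditional probability at least $cx$. By maximality of $w(U)$, we get $p^2/2\le(1-cx)^{\lfloor U/v\rfloor}$. Thus $x\le Cv/U$. By Fubini's theorem, some realization of $\tilde D$ serves as $\gamma$.
\end{proof}

\begin{lemma}\label{pass}
There are $B_1,C_1\ge4$ with the following property. If $U\ge B_1v$ and $w(U)\ge1$, the curve in \eqref{curve} satisfies, for $t\ge1$ and $x$ of level $b$,
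\[
\PP\Big[P_{x,\omega}\big[\CC_v,\ \max_{j\le v}|D_j-\gamma_j|\le C_1t\,w(U)\big]<e^{-C_1t}\ \Big|\ \F_b\Big]\le e^{-t}.
\]
\end{lemma}

\begin{proof}
Put $s=w(U)$ and let $i\le v$. If $B_1$ is large, the event $\CC_i\cap\{|D_i-\gamma_i|<4s\}$ has probability at least $p/2$. Following it by a fresh start and using \eqref{curve}, we get
\[
P_0\big[\CC,\ \max_{j\le v-i}|D_j-(\gamma_{i+j}-\gamma_i)|\ge8s\big]\le C/B_1\le p/2.
\]
As $D_1=0$ on $\CC$, this also shows that $|\gamma_{i+1}-\gamma_i|<8s$. Now restart one walk. A piece beginning $i$ levels above $x$ is required to respect $\CC$ and to stay within $8s$ of the shifted curve. For small $\delta$, each piece fails with probability at most $1-c$. Each piece, with its forced step, adds at most $16s$ to the distance from $\gamma$.
\end{proof}

\subsection{Two Walks in the Same Environment}
Let $P^{(2)}$ be the annealed law of two walks from $0$ which share the environment and are independent given it. The \emph{gap} of two walks at level $j$ is $|Y_j-Y'_j|$.

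\begin{proposition}\label{split}
There is $c_1>0$ such that, for every large $u$, some integer $v\in[c_1u,u/c_1]$ satisfies
\[
P^{(2)}\big[\text{both walks lie in }\CC,\ |D_v-D'_v|\ge w(u)\big]\ge c_1.
\]
\end{proposition}

\begin{proof}
Let $n(u)$ be the least $n$ such that, with probability at least $p^2/2$, both walks lie in $\CC$ and the gap reaches $2w(u)$ by level $n$. By Jensen's inequality, both lie in $\CC$ with probability at least $p^2$. So $n(u)\le n$ whenever the gap reaches $2w(u)$ by level $n$ with probability at least $1-p^2/2$. In particular $n(u)$ is finite, by ellipticity. It is nondecreasing. We shall prove that, for a large constant $\Lambda$,
\begin{equation}\label{rec}
n(\Lambda u)\le\tfrac12\Lambda\,n(u)+O(u)\qquad(u\to\infty).
\end{equation}

Suppose not. Take a sequence $u\to\infty$ along which $(n(\Lambda u)-\Lambda n(u)/2)/u\to\infty$. Put $U=\Lambda u$ and $R=w(U)$. Along a subsequence, $f(\varepsilon,\theta)=\lim q(\theta U,\varepsilon R)$ exists for all rational $\varepsilon,\theta>0$.

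\smallskip\noindent\emph{Step 1. For each $\varepsilon$, we have $f(\varepsilon,\theta)=o(\theta)$ as $\theta\to0$.}

Otherwise there are $\varepsilon,\varepsilon'>0$ with $f(\varepsilon,\theta)>\varepsilon'\theta$ for arbitrarily small $\theta$. Apply Lemma \ref{pass} to the lengths $\lfloor\theta U\rfloor$ and $B_1\theta U$, with $t=2\log(1/\theta)$. By \eqref{dbl}, its tube around $\gamma$ has radius at most $\varepsilon R/4$ when $\theta$ is small. On the other hand, with probability at least $\varepsilon'\theta/4$, a walk lies in $\CC$ and deviates from $\gamma$ by $\varepsilon R/2$ to one fixed side.

Start two walks at any stopping level. Ask the one lying further to that side to deviate, and the other to stay in the tube. This has conditional probability at least $e^{-C_1t}(c\varepsilon'\theta-\theta^2)$, which is positive for a suitable fixed $\theta$. It increases the gap by $\varepsilon R/4$ within $\theta U$ levels. A run of $\lceil8/\varepsilon\rceil$ such increases brings the gap to $2R$. Repeated trials give $n(U)=O(U)$, a contradiction.

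\smallskip\noindent\emph{Step 2. Brownian limit.} We claim that, for suitable deterministic $m_j$, the process $(Y_{[tU]}-m_{[tU]})/R$, $t\le2$, converges under $P_0$ to a Brownian motion. It is asymptotically independent of $\CC$, and its variance is an absolute constant.

Write $P^+=P_0[\,\cdot\,|\CC]$. For each $j$, the walk $\tilde X$ lies in $\CC$ and has $\tilde D_{j+1}=\tilde D_j$ with probability at least $c$. Therefore
\[
P^+\big[\max_{j+1\le\theta U}|D_{j+1}-D_j|\ge2\varepsilon R\big]\le Cq(\theta U,\varepsilon R).
\]
By Lemma \ref{ren}, every level is followed at a tight distance by a renewal. Seen from $r$ steps before that renewal, the future has conditional law within a factor $e^{\pm2\varepsilon_L}$ of $P^+$. Cover $[0,2U]$ by $O(1/\theta)$ overlapping windows and use Step 1. We obtain $\max_{j\le2U}|Y_{j+1}-Y_j|=o(R)$ in probability. So shifts by a tight number of levels are negligible.

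Now let $L\to\infty$ slowly. For fixed $\theta$, the increment paths of $Y$ over successive windows of length $\theta U$ can be coupled with independent copies of $D$ under $P^+$, with error $o(R)$ in probability. By Fubini's theorem, each copy stays within $\varepsilon R$ of a fixed curve, except with probability $Cf(\varepsilon,\theta)+o(1)$. Let $\varepsilon,\theta\to0$ slowly, with $f(\varepsilon,\theta)/\theta\to0$. After discarding an event of vanishing probability and centering, we have sums of i.i.d.\ variables bounded by $o(R)$.

Lindeberg's invariance principle applies to these sums. The event $\CC$ is approximated by $\CC_H$ with $H$ fixed, and the first window is negligible. Hence the same description holds under $P^+$. Finally, $R$ is a median of $\max_{j\le U}|D_j-\tilde D_j|$ under $P^+\otimes P^+$. This prevents the normalized variance from tending to $0$ or $\infty$, and determines its limit. The claim follows. Brownian scaling also gives
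\begin{equation}\label{ratio}
w(u)/R\to\Lambda^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3. Decoupling.} Put $a=w(u)/2$ and $n=\lfloor\theta U\rfloor$. Start two walks at any sites of level $0$, in the same environment. Stop them at the first level in $n\mathbb N$ at which the gap is at most $a$, or which is at least $U$. We claim that the total variation distance between their law and that of two independent annealed walks, stopped by the same rule, vanishes as $u\to\infty$ and then $\theta\to0$. The convergence is uniform in the starting sites.

Apply \eqref{M} to each pair of stopped paths. It then suffices to show that, with probability tending to one in the shared environment, the two ranges are at distance at least $r$ and have vanishing interaction.

Cut the paths at their hitting times of the levels $in$. By Proposition \ref{dir} and Lemma \ref{ren}(ii), with probability tending to one, each path has diameter $O(U)$ and stays above level $(i-1/2)n$ after hitting level $in$. Segments whose indices differ by at least $2$ then have total interaction $O(U^{2d}e^{-gn/2})$.

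It remains to consider both walks between their hitting times of levels $in$ and $(i+2)n$, when the gap at level $in$ exceeds $a$. We use exit probabilities as martingales, in the spirit of \cite{ZM01}. Condition on $\omega$ and on both paths up to level $in$. Put $y=Y_{in}+m_{(i+3)n}-m_{in}$ and
\[
F(z)=P_{z,\omega}\big[|Y_{(i+3)n}-y|>a/2\big],\qquad Z=\{z:\ z\cdot e_1\le(i+2)n,\ F(z)\ge1/2\}.
\]
Define $y'$ and $F'$ likewise from the second walk. Since $|y-y'|>a$, we have $F+F'\ge1$.

Let $\pi$ be the annealed mean of $F(X_{T_{in}})$. By Step 2, $\limsup_u\pi=o(\theta)$, uniformly in $i$. The processes $F(X_t)$ and $F'(X'_t)$ are martingales until level $(i+3)n$. So, except with probability $2\pi$, the segment of the second walk lies in $\{F'<1/2\}$, and hence in $Z$. Also, the first walk enters $Z$ during $[T_{in},T_{(i+3)n}]$ with probability at most $2\pi$. Let $H_Z$ be the time of its first visit to $Z$ from $T_{in}$ on.

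Suppose that $T_{in}\le t\le T_{(i+2)n}$, $t<H_Z$ and $d_1(X_t,Z)=s$. Following a shortest path to $Z$ gives $H_Z=t+s$ with conditional probability at least $\kappa^s$. For fixed $s$ these events are disjoint. So the expected number of such times $t$ is at most $2\pi\kappa^{-s}$. Thus the first segment comes within distance $r$ of $Z$ with probability at most $C\pi$. Before $H_Z$, its expected interaction with $Z$ is at most
\[
C\pi\sum_{s\ge1}\kappa^{-s}s^{d-1}e^{-gs}\le C\pi,
\]
by \eqref{R}. Summing over the $O(1/\theta)$ values of $i$ proves the claim.

\smallskip\noindent\emph{Step 4. Proof of \eqref{rec}.} An \emph{attempt} starts when the gap has a value $z\in[w(u),2R)$. It ends when the gap leaves $(w(u)/2,2R)$, when one of the walks violates the event $\CC$ based at the start of the attempt, or after $U$ levels. It \emph{succeeds} if the gap reaches $2R$ with no violation.

By Steps 2 and 3, with probability tending to $p^2$ no violation occurs and the gap divided by $R$ is asymptotically Brownian. Otherwise the attempt lasts $o(U)$ levels. The Brownian exit estimates, \eqref{ratio} and the fresh start give, for large $u$ and conditionally on the past,
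\[
P[\text{success}]\ge cz/R\ge c\Lambda^{-1/2},\qquad E[\text{duration}]\le CUz/R.
\]
Here $c$ and $C$ do not depend on $\Lambda$. At most one attempt succeeds by the time the gap reaches $2R$. Up to that time, the mean number of attempts is therefore at most $C\sqrt\Lambda$, and their mean total duration is at most $CU$.

Between attempts we wait for the gap to reach $w(u)$. Start a third walk at the current position of the first. By the fresh start, with conditional probability at least $c$ these two separate by $2w(u)$ within $n(u)$ levels. One of them is then at gap at least $w(u)$ from the second walk. By symmetry, each wait has mean at most $Cn(u)$.

Markov's inequality now gives $n(U)\le C\sqrt\Lambda\,n(u)+CU$. If $C\sqrt\Lambda\le\Lambda/2$, this contradicts the choice of the sequence. So \eqref{rec} holds.

\smallskip\noindent\emph{Step 5.} Iterating \eqref{rec} gives $n(u)\le Cu$. At the level where the gap reaches $2w(u)$, make a fresh start. By Lemma \ref{many}(i), both walks continue in $\CC$ with probability at least $c$. By \eqref{curve} with $U=u/B^3$, we may also require both to stay within $w(u)/2$ of a common curve for $\theta u$ levels, where $\theta$ is a small constant. The gap is then at least $w(u)$ at the next multiple of $\lfloor\theta u\rfloor$. Only boundedly many multiples can occur, and one of them serves as $v$.
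\end{proof}

\section{On the Separation of Walks in a Typical Environment}\label{s4}

We bound quenched probabilities from below by means of \emph{guided walks}. A guided walk is built from successive pieces. The law of each piece depends only on the past and on the environment below its last level, and has density at most some $Z_i$ with respect to the quenched law. Suppose that, with probability at least $1-\varepsilon$ over environment and path, the guided path lies in an event $E$ and $\prod_iZ_i\le1/\delta$. Then $P_{x,\omega}[E]\ge\delta/2$, except with probability $2\varepsilon$.

\begin{lemma}\label{keep}
For every $\varepsilon\in(0,1)$ there is $\delta>0$ with the following property. For each integer $u\ge1$ there is a curve $\gamma$ such that, for $x$ of level $b$,
\[
\PP\Big[P_{x,\omega}\big[X\text{ stays in $x+K$ up to }T_{b+u},\ \max_{j\le u}|D_j-\gamma_j|\le w(\varepsilon u)\big]<\delta\ \Big|\ \F_b\Big]\le\varepsilon.
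\]
\end{lemma}

\begin{proof}
For bounded $u$ use forced steps and $\gamma=0$. So let $u$ be large. Fix a large constant $A$, then a large integer $n=n(\varepsilon)$, and put $v_j=\varepsilon uA^{-j}$.

For $v,U$ as in Lemma \ref{pass}, let $t$ be the least integer $t\ge1$ for which the path event of that lemma has quenched probability at least $e^{-C_1t}$. Let $Q$ be the quenched law conditioned on this event. Given the past, $t$ has an exponential tail. In each case below we concatenate $J\le CA^{3n}/\varepsilon$ pieces, with densities at most $Ce^{C_1t}$. The product of these bounds is tight, uniformly in $u$. It remains to keep the guided walk within $w(\varepsilon u)$ of a curve, with probability close to one.

\emph{Case 1: $w(v_{j-1})>A^2w(v_j)$ for all $n<j\le3n$.} Use $Q$ with $U=v_{3n}$ and $v=\lfloor U/B_1\rfloor$. The maximal distance from the concatenated curve has mean at most $CJw(v_{3n})\le CA^{-n}\varepsilon^{-1}w(\varepsilon u)$. For large $n$, Markov's inequality concludes.

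\emph{Case 2: $w(v_{j-1})\le A^2w(v_j)$ for some $n<j\le3n$.} Let $v$ be given by Proposition \ref{split} at scale $v_j$. Put $U=v_{j-1}$ and $s=w(U)$. If $A$ is large, then $U\ge B_1v$ and the bound in \eqref{curve} is at most $c_1/4$. Two independent samples from $Q$ in the same environment then end at gap at least $w(v_j)\ge s/A^2$ with probability at least $c_1/2$.

Let $Q^+$ be the law of the sample with the larger $D_v$, and $Q^-$ that of the other, with ties broken at random. Then $Q^\pm\le2Q$, and the annealed means of $D_v$ under these laws differ by at least $cs$. Let $\bar m$ be the midpoint of the two means.

Each piece now consists of $L$ forced steps followed by a sample of $Q^+$ or $Q^-$. Let $\Delta_i$ be the total displacement after $i$ pieces, minus $i\bar m$. Use $Q^-$ next if $\Delta_i>0$, and $Q^+$ otherwise. The increments of $\Delta_i/s$ have uniformly exponential tails. By the fresh start, conditioning on the past changes their means by $O(\varepsilon_L)$. So for a large constant $L$, the process $\Delta_i/s$ has a drift of size at least $c$ towards $0$. It follows that $\sup_iEe^{c|\Delta_i|/s}\le C$.

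Except with probability $\varepsilon/4$, the walk therefore stays within $Cs\log(J/\varepsilon)$ of a curve. Since $s\le2A^{-\alpha n}w(\varepsilon u)$, this is at most $w(\varepsilon u)$ for large $n$.
\end{proof}

\begin{lemma}\label{widen}
For all $k$ there are $\Lambda_k,C_k$ with the following property. For each $u\ge1$ there is an integer $T(u)\in[u,\Lambda_ku]$ such that every $k$-cloud of separation at least $S\ge0$ satisfies
\[
\PP\big[\cc(T(u),S+w(u))>C_k\,\big|\,\F_\sigma\big]\le1/8.
\]
\end{lemma}

\begin{proof}
For bounded $u$ use \eqref{ell}. Otherwise take $v$ from Proposition \ref{split}. Take the curve $\gamma$ of Lemma \ref{keep} for the length $v$ and a small $\varepsilon$. For one choice of sign, say the positive one,
\[
P_0[\CC_v,\ D_v-\gamma_v\ge w(u)/2]\ge c_1/4.
\]
Choose quantiles $w(u)/2\le q_1\le\dots\le q_{k+1}$ such that each event $E_i=\CC_v\cap\{D_v-\gamma_v\in[q_i,q_{i+1}]\}$ has probability at least $c_1/(4k)$. Given any past, $E_i$ has quenched probability at least $c/k$ with probability at least $c/k$.

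Order the walks of a tuple by their second coordinates, and guide each through $J$ pieces of length $v$. Walk $i$ is conditioned on $E_i$ in the first $4i$ pieces in which that event has quenched probability at least $c/k$. In its other pieces it is conditioned on the event of Lemma \ref{keep}.

Choose $J=J(k)$ large, and then $\varepsilon$ small. With probability as close to one as we wish, every walk $i$ finds its $4i$ special pieces and all densities are bounded. Its displacement minus $J\gamma_v$ is then within $Jw(\varepsilon v)$ of $[4iq_i,4iq_{i+1}]$. So walk $i+1$ gains at least $4q_{i+1}-2Jw(\varepsilon v)\ge w(u)$ on walk $i$. Take $T(u)=Jv$. For the negative sign, reverse the order.
\end{proof}

\begin{proposition}\label{sep}
For each $k$ there is $C_k$ such that the following holds for every $k$-cloud at level $\sigma$, all $S\ge0$ and $t\ge1$, and all $1\le u\le U$ with $U$ an integer. Put $\Delta=C_k(t+\log(U/u))$.
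\begin{enumerate}
\item[(i)] If the separation is at least $S$, then $\PP[\max_{j\le U}\cc(j,S-w(u))>\Delta\,|\,\F_\sigma]\le e^{-t}$.
\item[(ii)] If $U\ge C_ktu$, then for every $j_0\ge0$,
\[
\PP\Big[\cc(j_0+U,S+w(u))>\max_{j_0\le j\le j_0+U}\cc(j,S)+\Delta\ \Big|\ \F_{\sigma+j_0}\Big]\le2e^{-t}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $u_i=uB^i$ for $i\in\Z$. Say that a descendant is on \emph{rung} $i$ if its separation is at least $S-w(u)+w(u_i)$. We start on rung $0$. Extend Lemma \ref{widen} to arguments less than $1$ by taking $T=1$ and one forced step.

From rung $i$ we make the following move. Let $T=T(u_{i+1})$. Retain the tuples whose walks stay in the tubes of Lemma \ref{keep} for the length $T$, with $\varepsilon=\min\{(16k)^{-1},(\Lambda_kB^3)^{-1}\}$. They lose at most $2w(u_{i-2})\le w(u_i)-w(u_{i-1})$ of separation, so they remain on rung $i-1$. Their fraction stays above some $c_k>0$, except with probability $1/8$.
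\begin{itemize}
\item If the fraction falls below $c_k$, end the move there by a restart, on rung $i-1$.
\item Otherwise end it after $T$ levels. Take the descendant of Lemma \ref{widen} if its cost is at most $C_k$; it is on rung $i+1$. If not, take the retained tuples, on rung $i-1$.
\end{itemize}
A move costs at most $C_k$, also at its intermediate levels. It goes up with conditional probability at least $3/4$. An upward move from rung $i$ lasts at least $u_i$ levels. So $C(t+\log(U/u))$ moves cover $U$ levels, except with probability $e^{-t}$.

(ii) For $0\le i<\lceil t\rceil$, apply Lemma \ref{widen}, at scale $Bu$, to the cheapest descendant of separation at least $S$ at level $\sigma+j_0+iT(Bu)$. Except with probability $8^{-t}$, one of these trials gives separation $S+2w(u)$ at additional cost at most $C_k$. Apply (i) from the first success.
\end{proof}

We shall also need the fact that the loss of mass is sublinear in the number of levels.

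\begin{lemma}\label{lin}
For all $\lambda,\varepsilon>0$ there is $C=C(\lambda,\varepsilon)$ such that $\EE[(A_\sigma/A_{\sigma+n})^\lambda|\F_\sigma]\le Ce^{\varepsilon n}$ for all $n$ and all finite stopping times $\sigma$.
\end{lemma}

\begin{proof}
We may take $\lambda$ to be an integer. Fix a small $\varepsilon'$, then $L\ge r$ with $\varepsilon_L\le\varepsilon'$, and then a large $u$. Let $\gamma$ and $\delta$ be given by Lemma \ref{keep} for $\varepsilon'$ and $u$.

A \emph{round} consists of $L$ forced steps, a crossing of $u$ levels in the tube, and $C\varepsilon'u$ further levels. In the last part we prescribe the steps so that the transversal displacement of the round is exactly $\lfloor\gamma_u\rfloor$. Since $K$ is convex and $e_1$ is interior to it, the tube crossing can always be replaced by a prescribed path of length at most $Cu$ in the cone. So the quenched probability of a round is at least a variable $Z$ which depends on a truncated cone. We have $Z\ge e^{-Cu}$ always, and $Z\ge\kappa^L\delta e^{-C\varepsilon'u}$ with probability at least $1-\varepsilon'$. For large $u$, this gives $\EE Z^{-1/u}\le e^{C\varepsilon'}$.

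Take $k=\lambda u$. Use \eqref{ell} to separate the walks so widely that their truncated cones have total mutual interaction at most $\varepsilon'$. Rounds preserve the separation. By \eqref{M} and Jensen's inequality, each round satisfies $\EE[e^{\lambda\cdot\mathrm{cost}}|\text{past}]\le e^{C\varepsilon'\lambda u}$. Conclude by \eqref{link}, choosing $C\varepsilon'\lambda\le\varepsilon$.
\end{proof}

\section{Estimates for the Quenched Crossing Probability}\label{s5}

\subsection{Renormalization}
Put $\delta_1=\delta_0/2$. For each $k$ choose $B_k$ large. For $v\ge1$, take the curve of \eqref{curve} with $U=B_kv$. A \emph{$v$-piece} retains, for $j\le v$, the tuples whose walks all respect $\CC_j$ and have stayed within $4w(B_kv)$ of this curve. It fails if their fraction drops below $\delta_1^k$. By Lemma \ref{many}(ii), \eqref{curve} and Markov's inequality,
\begin{equation}\label{piece}
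\begin{gathered}
\text{a $v$-piece begun at separation $\ge s_k$ fails with probability at most $2e^{-k}$,}\\
\text{and it loses at most $8w(B_kv)$ of separation.}
\end{gathered}
\end{equation}

The next lemma finds a well separated part of the surviving mass at all levels of a range simultaneously. It is essential that $C_2$ depends on neither $A$ nor $k$.

\begin{lemma}\label{fall}
There is $C_2$ with the following property. For $A\ge1$ and $k\ge A+3$, there are $t_0,u_0$ such that for every $k$-cloud, all $M\ge1$, all integers $t\ge t_0$ and all $U\ge u_0e^t$,
\[
\PP\big[\exists j\in[U,MU]:\ \cc(j,w(Ue^{-t}))>\cc(j,0)+C_2t\ \big|\ \F_\sigma\big]\le Me^{-At}.
\]
\end{lemma}

\begin{proof}
Put $n=2+2/\alpha$, $u_i=\lfloor Ut^{-ni}\rfloor$ and $I=\lfloor t/(n\log t)\rfloor$. Each $j\in[U,MU]$ lies in $[b,b+u_I]$ for one of at most $3Me^t$ multiples $b$ of $u_I$. Fix $b$. For $1\le i<I$, call $i$ \emph{successful} if
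\[
\cc(b-u_{i+1},w(u_i/t))\le\cc(b-u_{i+1},0)+t.
\]
Let $A'=2n(A+2)$. Apply Proposition \ref{sep}(ii) on $[b-u_i,b-u_{i+1}]$, with $S=0$, scale $u_i/t$, and $A'\log t$ in place of $t$. For large $t_0$, the index $i$ is unsuccessful with conditional probability at most $2t^{-A'}$. These intervals are consecutive. So no index is successful with probability at most $(2t^{-A'})^{I-1}\le e^{-(A+2)t}$.

From the cloud given by the first successful $i$, run $2u_{i+1}$-pieces with restarts up to level $\sigma+b+u_I$. By \eqref{dbl} and \eqref{piece}, $t$ pieces lose at most
\[
16t\,(4B_kt^{1-n})^\alpha\,w(u_i/t)\le w(u_i/t)/2
\]
of separation. What remains is at least $w(u_i/(Bt))\ge w(Ue^{-t})$, and this is at least $s_k$ if $u_0$ is large. These pieces cost at most $t\log(1/(\kappa\delta_1))$. They suffice except with probability $(2e^{-k})^t\le e^{-(A+2)t}$. Take $C_2=1+\log(1/(\kappa\delta_1))$ and sum over $b$.
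\end{proof}

\begin{proposition}\label{epi}
For every $\lambda\ge1$ there is $C=C(\lambda)$ with the following property. For each $N$ and each stopping time $\sigma$ there is, on $\{\sigma<N\}$, a stopping time $\rho\in(\sigma,N]$ such that, with $\LL=\log(A_\sigma/A_\rho)$,
\[
\PP[\rho<N|\F_\sigma]\le\tfrac12,\qquad
\EE[(\rho-\sigma)e^{\lambda\LL};\rho<N|\F_\sigma]\le C,\qquad
\EE[e^{\lambda\LL};\rho=N|\F_\sigma]\le CN.
\]
\end{proposition}

\begin{proof}
Put $A=2(\lambda C_2+2)+1$. We shall choose $k\ge A+3$, then $M$, and then $u_*\ge u_0$.

A \emph{state} is a $k$-cloud together with a scale $u\ge u_*$, such that the separation is at least $w(u)$. We define a transition, which produces a descendant and a new scale $u'$. Run a $v$-piece with $v=\lfloor u/(B^4B_k)\rfloor$. By \eqref{piece}, it keeps separation at least $w(u)/2\ge w(u/B)$.

(a) If the piece fails, take the cloud given by the restart, and put $u'=u/B$.

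Otherwise let $j_*$ be the smaller of $\lfloor Mu\rfloor$ and the first $j$ with $\cc(j,0)>\log(2/\delta_1)$. Then $j_*>v$ and $\cc(j_*,0)\le C$.

(b) If $j_*=\lfloor Mu\rfloor$, put $U=j_*$.

(c) If $j_*<\lfloor Mu\rfloor$, put $U=v$.

In both cases let $t$ be the least integer $t\ge t_0$ such that
\[
Ue^{-t}<u_*\qquad\text{or}\qquad\cc(j_*,w(Ue^{-t}))\le\cc(j_*,0)+C_2t.
\]
Put $u'=Ue^{-t}$. Take the cheapest descendant $j_*$ levels ahead, requiring separation $w(u')$ if $u'\ge u_*$. We claim that, conditionally on the state,
\begin{equation}\label{drift}
\EE\big[e^{\lambda\cdot\mathrm{cost}}(u/u')^a\big]\le1/4,\qquad a=1,2.
\end{equation}

Case (a) contributes at most $2e^{-k}(\kappa\delta_1)^{-\lambda}B^2$. Fix $k$ so that this is at most $1/12$.

By Lemma \ref{fall} applied to the single level $\lfloor Mu\rfloor$, case (b) contributes at most $C(k,\lambda)/M$. Fix $M$ so that this is at most $1/12$.

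In case (c), a fraction at least $\delta_1^k/2$ of the tuples respects $\CC_v$ but not $\CC$. So (c) has probability at most $C_kP_0[\CC_v\setminus\CC]$, which tends to $0$ as $u_*\to\infty$. By Lemma \ref{fall}, the variable in \eqref{drift} has second moment at most $C(k,\lambda,M)$ on this case. By the Cauchy--Schwarz inequality, (c) contributes at most $1/12$ for large $u_*$. This proves \eqref{drift}.

Start from $\Pi_\sigma(0,\cdot)^{\otimes k}$, and use \eqref{ell} to reach a state of scale $u_*$. Make transitions until the scale falls below $u_*$ or the level reaches $N$. Let $\rho$ be the smaller of $N$ and the final level. By \eqref{link}, $\LL$ is at most the total cost. Let $u_n$ and $Z_n$ be the scale and the total cost after $n$ transitions. By \eqref{drift},
\begin{equation}\label{iter}
\EE\big[e^{\lambda Z_n}(u_*/u_n)^a;\ n\text{ transitions are made}\,\big|\,\F_\sigma\big]\le C4^{-n},\qquad a=1,2.
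\end{equation}

Since costs are nonnegative, \eqref{drift} also gives $\PP[\rho<N|\F_\sigma]\le\sum_{n\ge1}4^{-n}$. This is the first bound.

For the second bound, note that $\rho-\sigma\le C+M\sum_nu_n$, where the sum is over the states from which a transition is made. By \eqref{drift} with $a=2$, the cost $Z'$ incurred after the $n$th state satisfies $\EE[e^{\lambda Z'};\rho<N\,|\,\text{past}]\le(u_*/u_n)^2$. Multiply by $e^{\lambda Z_n}u_n$ and sum, using \eqref{iter} with $a=1$.

For the third bound, note that a state below level $N$ has scale at most $N\vee u_*$. Since $u'\le Mu$, one further transition satisfies $\EE e^{\lambda\cdot\mathrm{cost}}\le M$. Sum \eqref{iter} with $a=1$ again.
\end{proof}

\subsection{Proof of Theorem \ref{cross}}
Suppose that $\PP[A_N<N^{-\eta}]>N^{-\beta}$ along a sequence $N\to\infty$. Let $\QQ$ be $\PP$ conditioned on this event, so that $\QQ\le N^\beta\PP$. By Jensen's inequality,
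\begin{equation}\label{ent}
E_\QQ\xi\le\beta\log N+\log\EE e^\xi.
\end{equation}

\smallskip\noindent\emph{Step 1. A stationary sequence with positive loss.}
Iterate Proposition \ref{epi}, with $\lambda=1+24(\beta+1)/\eta$, to get levels $0=\sigma_0\le\sigma_1\le\cdots$, constant once they reach $N$. Call $[\sigma_i,\sigma_{i+1})$ the $i$th \emph{episode}. Let $m=\lceil(\beta+1)\log_2N\rceil$. Then $\QQ[\sigma_m<N]\le1/N$.

For $i<m$ with $\sigma_{i+1}<N$, put
\[
H_i=\sigma_{i+1}-\sigma_i,\qquad\LL_i=\log(A_{\sigma_i}/A_{\sigma_{i+1}}).
\]
Otherwise put $H_i=\LL_i=0$. By \eqref{ent} and Proposition \ref{epi},
\begin{equation}\label{tight}
E_\QQ\sum_i\big(\LL_i+\log(1+H_i)\big)\le Cm.
\end{equation}

Choose $x$ so large that $\EE[\exp(\frac\lambda2\LL_i\mathbf 1_{\LL_i>x})|\F_{\sigma_i}]\le2$. By \eqref{ent}, the $\LL_i$ exceeding $x$ have total $\QQ$-mean at most $(4\beta+4)\lambda^{-1}\log N$. Similarly, on $\{\sigma_m=N\}$ the episode ending at $N$ contributes mean loss at most $(\beta+2)\lambda^{-1}\log N$. The total loss up to $N$ exceeds $\eta\log N$. Hence, for large $N$,
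\begin{equation}\label{pos}
E_\QQ\sum_i(\LL_i\wedge x)\ge\tfrac12\eta\log N.
\end{equation}

Let $\Gamma_j$ be the density of $\QQ$ with respect to $\PP$ on $\F_j$, and put $\Theta_i=\log^+(\Gamma_{\sigma_{i+1}}/\Gamma_{\sigma_i})$. The negative part of each such logarithm has $\QQ$-mean at most $1$. So $E_\QQ\sum_{i<m}\Theta_i\le\beta\log N+m\le2m$. If $\xi$ is $\F_{\sigma_{i'}}$-measurable and $\EE[e^\xi|\F_{\sigma_i}]\le1$, a change of measure gives
\begin{equation}\label{transfer}
E_\QQ\exp(\xi-\Theta_i-\dots-\Theta_{i'-1})\le1.
\end{equation}

Shift the index by an independent uniform element of $\{0,\dots,m-1\}$. The shifted sequences $(H_i,\Theta_i,\LL_i)_{i\ge0}$ are tight. Let $\mathbf P$ be a subsequential limit of their laws. It is stationary. By \eqref{tight} and Fatou's lemma, $\log(1+H_0)$, $\Theta_0$ and $\LL_0$ are $\mathbf P$-integrable. By \eqref{pos}, $\LL_0$ has positive mean.

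Let $\bar H\le\infty$, $\bar\Theta$ and $\bar\LL$ be the limits of the ergodic averages. We shall show that $\bar\LL=0$ a.s., which is a contradiction.

Below, sums run over a \emph{window} of $J$ consecutive episodes, beginning at the random index. The window contains the episode ending at $N$, or passes the index $m$, with probability $O(J/m)\to0$. A window beginning after that episode has no loss. We may therefore restrict attention to windows ending below $N$. We bound $\QQ$-probabilities of open events only, so the bounds pass to $\mathbf P$.

\smallskip\noindent\emph{Step 2. $\bar\LL=0$ on $\{\bar H<\infty\}$.}
Fix integers $b,\lambda'\ge1$. Apply Lemma \ref{lin}, with exponent $\lambda'$ and $\varepsilon=1/b$, to the loss in those levels of the window that lie within $bJ$ of its start. By \eqref{transfer},
\[
\mathbf P\Big[\sum H_i<bJ,\ \ \lambda'\sum\LL_i>\sum\Theta_i+2J\Big]\le C(b,\lambda')e^{-J}.
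\]
So $\lambda'\bar\LL\le\bar\Theta+2$ on $\{\bar H<b\}$. Let $\lambda'\to\infty$, and then $b\to\infty$.

\smallskip\noindent\emph{Step 3. $\bar\LL=0$ on $\{\bar H=\infty\}$.}
Here most levels belong to long episodes, while these episodes carry only a small share of $\sum\Theta_i$. We use them to restore the separation lost in the short ones.

Fix $b$ and $\varepsilon_0>0$. Choose, in this order, $k$ large, $\varepsilon$ small, and large integers $R$, $G$, $J$.

We first record two estimates for a cloud of separation at least $S$. There are $c_k>0$ and $C_k'\ge1$, and for large $G$ an integer $n_G$, such that, conditionally on the past,
\begin{equation}\label{two}
\EE\Big[\sup_{j\ge1}\frac{e^{c_k\cc(j,S)}}{C_k'\,j}\Big]\le\frac12,\qquad
\EE\Big[\frac{e^{c_k\cc(n_G,S+G)}}{G}\Big]\le\frac12.
\end{equation}
The first follows from Proposition \ref{sep}(i) with $u=1$, summed over dyadic $U$; recall that $w(1)=0$. For the second, take $u\le CG^{1/\alpha}$ with $w(u)\ge G$, and put $n_G=\lceil C_kGu\rceil$. Then
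\[
\PP[\cc(n_G,S+G)>C_k(t+\log G)]\le3e^{-t}\qquad(t\ge1).
\]
For $t\le G$ this follows from the two parts of Proposition \ref{sep}. For $t>G$ it follows from \eqref{ell} and part (i). A small $c_k$ now gives \eqref{two}.

Divide the window into consecutive \emph{groups} of $J'=\lfloor\zeta\varepsilon J/(16R)\rfloor$ episodes, with a possible remainder. Let $\mathcal W$ be the event that
\begin{gather*}
\sum\Theta_i<bJ,\qquad\sum_{i:H_i>R}(1+\Theta_i+\log H_i)<\varepsilon J,\\
\sum_{i\in\text{group}}\lfloor(H_i-R)^+/n_G\rfloor>3J\quad\text{for every group}.
\end{gather*}
The number of groups is bounded as $J\to\infty$. By the ergodic theorem, the $\mathbf P$-probability of $\{\bar\Theta<b,\bar H=\infty\}\setminus\mathcal W$ tends to $0$ as $J\to\infty$ and then $R\to\infty$, for any choice of $G=G(R)$.

\emph{Construction of a descendant.} Let $\sigma$ be the first level of the window. Start from $\Pi_\sigma(0,\cdot)^{\otimes k}$ and use \eqref{ell} to reach separation $S_0=\lceil\varepsilon J\rceil$. This costs at most $C_k\varepsilon J$ and takes at most $J$ levels.

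Call a later level \emph{passive} if it is among the first $R$ levels of its episode, and \emph{active} otherwise. The status of level $j$ is $\F_j$-measurable. We keep a lower bound $S$ for the separation, initially $S_0$, and we abandon the construction if $S<S_0/2$. We take $J$ so large that $S_0/2\ge s_k$.
\begin{itemize}
\item On each maximal passive interval, require $\CC_j$ of all walks, with restarts at the threshold $\delta_0^k$. Lower $S$ by $2/\zeta$ at each level.
\item On an active interval, while $S<S_0$, make \emph{widenings}. A widening lasts $n_G$ levels, takes the cheapest descendant of separation $S+G$, and raises $S$ by $G$. The rest of the interval, including an unfinished widening, forms a last block. At its end, take the cheapest descendant of separation $S$.
\end{itemize}
There are at most $RJ$ passive levels. So the number of completed widenings is at most $1+2RJ/(\zeta G)$. For large $G$ and $J$, this is at most $\varepsilon J/\log G$.

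On $\mathcal W$, each group has room for more than $J$ widenings. Hence $S\ge S_0$ at some level of every group. From one such level to the next, or to the end of the window, $S$ drops by at most $2J'R\cdot2/\zeta\le S_0/4$. The construction is therefore not abandoned on $\mathcal W$.

\emph{Passive cost.} Let $F$ be the number of failures, and $n_R$ the number of episodes with $H_i>R$. There are at most $F+n_R+1$ passive pieces. By Lemma \ref{many}(ii), the factor $\frac12e^{k\mathbf 1_{\rm failure}}$ of each piece has conditional mean at most $1$. By \eqref{transfer}, $(k-1)F\le\sum\Theta_i+3J$, except with $\QQ$-probability $e^{-J}$. On $\mathcal W$, the passive cost is then at most
\[
\Big(\frac{(b+3)J}{k-1}+\varepsilon J+1\Big)\log\frac1{\kappa\delta_0}.
\]

\emph{Active cost.} For an episode with $H_i>R$, let $Z_i$ be the cost of its active interval, and $n_i$ its number of completed widenings. Put
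\[
\xi_i=c_kZ_i-n_i\log G-\log(C_k'H_i),
\]
and put $\xi_i=-\infty$ for the other episodes. Assign to a completed widening the factor $e^{c_k\cdot\mathrm{cost}}/G$, and to a last block of length $j$ the factor $e^{c_k\cdot\mathrm{cost}}/(C_k'j)$. The type of a block is not known when it begins, but the sum of the two bounds in \eqref{two} shows that its factor has conditional mean at most $1$. Therefore $\EE[e^{\xi_i}|\F_{\sigma_i}]\le1$.

By \eqref{transfer}, the variable $\chi_i=(\xi_i-\Theta_i)^+$ satisfies $E_\QQ\chi_i^2\le2$. So $\sum\chi_i^2\le J/\sqrt\varepsilon$, except with $\QQ$-probability $2\sqrt\varepsilon$. On $\mathcal W$ at most $\varepsilon J$ terms are non-zero, and then $\sum\chi_i\le\varepsilon^{1/4}J$. Together with the definition of $\mathcal W$ and the bound on $\sum n_i$, this gives $\sum Z_i\le C_k\varepsilon^{1/4}J$.

\emph{Conclusion.} With $k$ large and then $\varepsilon$ small, the total cost is at most $\varepsilon_0J$. By \eqref{link},
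\[
\mathbf P\Big[\mathcal W,\ \sum\LL_i>\varepsilon_0J\Big]\le2\sqrt\varepsilon+e^{-J}.
\]
Let $J\to\infty$, then $R\to\infty$, and then $\varepsilon\to0$. We get $\bar\LL\le\varepsilon_0$ a.s.\ on $\{\bar\Theta<b,\bar H=\infty\}$. As $b$ and $\varepsilon_0$ are arbitrary, the proof is complete.\qed

\section{The Ballistic Regime}\label{s6}

\subsection{Proof of Theorem \ref{main}}
Let $\ell'$ be a unit vector with $|\ell'-\ell|<\zeta/2$. Then $x\cdot\ell'\ge\zeta|x|/2$ on $K$. So the linear forms
\[
-x\cdot\ell'\qquad\text{and}\qquad\pm x\cdot e_i-2\zeta^{-1}x\cdot\ell'\quad(1\le i\le d)
\]
are nonpositive on $K$. It suffices to treat $b\le1$. Let $B_L$ be the set on which $x\cdot\ell'<L$ and all these forms are less than $bL$. With its boundary, it lies in a ball of radius $C_3L$. Its \emph{front} is the part of the boundary where $x\cdot\ell'\ge L$.

Put $N=\lceil4L/\zeta\rceil$. Call $\omega$ \emph{good} if $\Pi_N(y,\cdot)$ has mass at least $N^{-1/2}$ for all $|y|\le L^2$. By Theorem \ref{cross}, $\omega$ is good except with probability $O(L^{-\beta})$, for every $\beta$. Fix a good $\omega$ and a starting point $|x|\le L^2/2$.

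From any site of $x+B_L$, with probability at least $N^{-1/2}$, the walk leaves through the front while none of the forms exceeds its current value. To leave elsewhere, some form has to cross $cL$ thresholds, spaced further apart than its largest one-step increment. The strong Markov property at these crossings gives
\begin{equation}\label{exit}
P_{x,\omega}[\text{the exit from $x+B_L$ is not through the front}]\le Ce^{-c\sqrt L},
\end{equation}
with $c$ depending on $b$. This proves (ii).

From any site of $x+B_L$, a step $e_1$ followed by a cone crossing leaves the box without returning to that site. The mean exit time is thus at most $CL^{d+1/2}$, from every starting site. By the Markov property, the exit time exceeds $L^{d+1}$ with probability at most $Ce^{-c\sqrt L}$.

Now take $\ell'=\ell$ and $b=1/2$. Let $t_n$ be the first time that $X\cdot\ell\ge2^n$. Apply these estimates with $L=2^n$, from $0$ and from $X_{t_n}$. For every $\beta$, except with probability $O(2^{-n\beta})$,
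\[
t_n\le2^{n(d+1)},\qquad\max_{t\le t_n}|X_t|\le C_32^n,\qquad\min_{t_n\le t\le t_{n+1}}X_t\cdot\ell\ge2^{n-1}.
\]
Enlarge $C_3$ if necessary, and let $K'=\{x:x\cdot\ell\ge|x|/(4C_3)\}\supset K$. Then, except with probability $O(2^{-n\beta})$, the walk stays in $K'$ at all times after $t_n$.

Consider the renewal structure for $h(x)=x\cdot\ell/|\ell|_\infty$ and the cone $K'$, with any number $L\ge r$ of forced steps. By Lemma \ref{ren}(ii), $W$ has moments of all orders. By the bound on $t_n$, so does $\tau_1$, under $P_0$ and hence under $P^\DD$.

Apply \eqref{lln} to the durations of the blocks, and to the positive and negative parts of their coordinate increments. Since $|X_{\tau_1}|\le\tau_1$, all limit points of $X_n/n$ lie within $C\varepsilon_L$ of $E^\DD X_{\tau_1}/E^\DD\tau_1$. Letting $L\to\infty$ shows that $X_n/n$ converges a.s.\ to a deterministic $v$. For any fixed $L$,
\[
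h(v)\ge e^{-4\varepsilon_L}\,E^\DD W/E^\DD\tau_1>0.
\]
This proves (i).\qed

\subsection{Proof of Corollary \ref{cor}}
Theorem \ref{main}(ii) with $\beta=J$ is condition $(P^*_J)|\ell$ of \cite{GVV}. The law $\PP$ is ergodic, by \eqref{M}. Under $\mathbf{(SMG)}_{C,g}$ with $g>2\log(2/\kappa)$, Theorems 1.1 and 1.2 of \cite{GVV} state that $(P_J^*)|\ell$ with $J>9d$ is equivalent to $(T')|\ell$, and that it implies the annealed invariance principle with non-degenerate covariance. Conversely, $(T')|\ell$ implies that $X_n\cdot\ell\to\infty$ a.s.; see \cite[Section 2.2]{GVV}.\qed

\end{document}
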